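\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title{Wall-crossing for Rational Cherednik algebras and quantum monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\param}{\mathfrak{p}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OCat}{\mathcal{O}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Mat}{\operatorname{Mat}}
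\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\begin{abstract}
Let $W$ be a complex reflection group acting on $\h$. After reduction modulo a large prime, the wall-crossing equivalences for the Rational Cherednik algebras of $W$ produce autoequivalences of the equivariant derived category of the orbifold $[(\h\oplus\h^*)/W]$. We prove that they form an action of the fundamental group of the complement of a toric arrangement, and that the induced action on $K$-theory is the monodromy of the quantum connection of the orbifold. This is the Cherednik algebra form of a conjecture of Bezrukavnikov and Okounkov. It holds for every $W$, although a symplectic resolution rarely exists. The proof identifies both sides with mutations of one exceptional collection, and so computes them from the character table of $W$.
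\end{abstract}
\maketitle

\section{Introduction}
\subsection{Cherednik algebras and derived equivalences}
Fix a complex reflection group $W$ acting on a space $\h$ of dimension $n$, and let $S\subset W$ be its set of reflections. The Rational Cherednik algebras $H_c$ of $W$ depend on a parameter $c$ in the space $\param$ of conjugation invariant functions on $S$. We follow the conventions of \cite{L1}. For $s\in S$, let $\zeta_s$ be the nontrivial eigenvalue of $s$ on $\h^*$. For $\lambda\in\Irr W$, let $c_\lambda$ be the scalar by which
$$\sum_{s\in S}\frac{2c(s)}{\zeta_s-1}s$$
acts on $\lambda$. The $c_\lambda$ are linear functions of $c$, rational with respect to the lattice $\param_\Z$ of \cite[Section 2.6]{L1}. Throughout, $\Lambda\subset\param_\Z$ is a sublattice of finite index on which the KZ twist is trivial and on which the $c_\lambda$ and the coordinates $h_{H,i}$ of \cite[Section 2.4]{L1} are integers. We put $\param_\R=\Lambda\otimes\R$.

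Rouquier conjectured, and Losev proved in \cite{L1}, that the categories $\OCat_c$ and $\OCat_{c+\psi}$ are derived equivalent for $\psi\in\param_\Z$. The equivalence is a composition of wall-crossing functors. Each of them is given by a Harish-Chandra bimodule and realizes Ringel duality at a generic point of a hyperplane. This leaves open what the compositions are. For quantizations of symplectic resolutions, Bezrukavnikov and Okounkov proposed an answer: in characteristic $p$, the compositions should categorify the monodromy of a differential equation that counts rational curves. We prove this for the Cherednik algebras of all $W$.

\subsection{Wall-crossing in characteristic $p$}
Consider the hyperplanes $c_\lambda-c_\mu=k$, where $k\in\Z$ and the function $c_\lambda-c_\mu$ is nonzero. Let $\param^\circ\subset\param$ be their complement. The components of $\param^\circ\cap\param_\R$ are called \emph{alcoves}. Fix an alcove $C_0$ whose closure contains $0$, and a base point $c_*\in C_0$. Set
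$$\Pi=\pi_1(\param^\circ/\Lambda,c_*),$$
with the convention that $\gamma\gamma'$ traverses $\gamma'$ first.

A \emph{gallery} is a sequence of alcoves $C_0,C_1,\ldots,C_r$ in which neighbors share a wall. It determines a path in $\param^\circ$ from $C_r$ to $C_0$ that passes each wall by a counterclockwise half-turn. The gallery is \emph{closed} if $C_r=C_0+\psi$ with $\psi\in\Lambda$. Closed galleries give generators of $\Pi$.

Let $\X=[V/W]$, where $V=\h\oplus\h^*$. The torus $\T=\Gm^2$ acts on $\X$ by scaling the two summands. Let $p\equiv1\pmod{|W|}$ be a large prime and $\F=\overline{\F}_p$. For $c\in\Lambda$, write $\bar H_c$ for the Cherednik algebra over $\F$.

While $c/p$ moves inside an alcove, away from its walls, the algebras $\bar H_c$ are Morita equivalent. When $c/p$ crosses a wall, they are related by the reduction of a wall-crossing functor. A closed gallery therefore gives a derived equivalence from $\bar H_{p\psi}=\bar H_0$ to $\bar H_0=D(\h)\#W$. After completion over its center, the last algebra is Morita equivalent to the completion of $\F[V]\#W$. We will see in Section \ref{S_wc} that the resulting functor has a canonical lift to an autoequivalence of
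$$\D=D^b\Coh^\T(\X_\F).$$
The group $K=K_0(\D)$ is free over $\Z[t^{\pm1},q^{\pm1}]$ with basis $[\OCat\otimes\lambda]$, $\lambda\in\Irr W$. Here $tq$ and $t^{-1}$ are the weights of the linear functions on $\h$ and on $\h^*$. Brauer characters identify $K$ with the corresponding group over $\C$.

\subsection{The quantum connection}
Now regard $\X$ as a complex orbifold, and put $\ii=\sqrt{-1}$. The equivariant Chen--Ruan cohomology of $\X$ consists of the class functions on $W$ with values in $\C[a,\hbar]$. We choose coordinates so that $\hbar-a$ and $a$ are the weights of the summands $\h$ and $\h^*$ of $V$.

Write the eigenvalues of $g\in W$ on $\h$ as $e^{2\pi\ii\theta_j(g)}$, $j=1,\ldots,n$, with $0\leqslant\theta_j(g)<1$. For a reflection $s$, let $\theta_s$ be the only nonzero exponent. The twisted classes of degree two are the functions $u$ supported on $S$. We identify them with the Cherednik parameters by
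\begin{equation}\label{eq:u}
u(s)=\frac{2\pi c(s)}{\sin\pi\theta_s}.
\end{equation}

Genus zero Gromov--Witten invariants define a product $\star_u$, which is a formal power series in $u$, and a flat connection $\nabla=d+z^{-1}du\,\star_u$. Let $L(u,z)$ be its fundamental solution with $L(0,z)=1$. We put $z=1$ unless stated otherwise, since $z$ can be restored by homogeneity.

Iritani's integral structure \cite{I}, in the equivariant form of \cite[Section 3]{CIJ}, attaches a flat section to every class in $K$. Substitute
$$t=e^{2\pi\ii a},\qquad q=e^{-2\pi\ii\hbar},$$
and let $\phi_\lambda(g)=\operatorname{tr}(g^{-1},\lambda)$. Then $\fs$ is the $\Z[t^{\pm1},q^{\pm1}]$-linear map given by
$$\fs(\OCat\otimes\lambda)=L(u,1)\widehat\Gamma\phi_\lambda,\qquad \widehat\Gamma(g)=\prod_{(\tau,f)}\Gamma(1-f+\tau).$$
The product runs over $2n$ eigenlines of $g$ in $\h$ and $\h^*$. For each line, $\tau$ is its weight and $e^{2\pi\ii f}$, $0\leqslant f<1$, is the eigenvalue.

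\subsection{Main result}
\begin{Thm}\label{Thm:main}
Let $W$ be any complex reflection group, and let $p\equiv1\pmod{|W|}$ be a sufficiently large prime.
\begin{enumerate}
\item There is a homomorphism $\gamma\mapsto\Phi_\gamma$ from $\Pi$ to the group of isomorphism classes of autoequivalences of $\D$ with the following property. If $\gamma$ comes from a closed gallery, then $\Phi_\gamma$ lifts the composition of the wall-crossing functors for the algebras $\bar H_c$ along this gallery.
\item The quantum connection of $\X$ converges near $c=0$ and extends to a $\Lambda$-periodic holomorphic connection on $\param^\circ$.
\item For all $\gamma\in\Pi$ and $F\in K$, the analytic continuation of $\fs(F)$ along $\gamma$ is $\fs(\Phi_\gamma F)$.
\end{enumerate}
\end{Thm}

In (3), flat sections are carried from $0$ to $c_*$ along the straight segment. The theorem shows that the monodromy is given by Laurent polynomials in $t,q$ with integer coefficients, and that the action of $\Phi_\gamma$ on $K$ is independent of $p$. Corollary \ref{Cor:algorithm} computes this action by a finite procedure.

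\subsection{Earlier work}
The conjecture of Bezrukavnikov and Okounkov is explained in \cite[Section 3.2]{O1} and \cite[Section 3.2]{O2}, where a proof for a class of Nakajima varieties is announced. For the Springer resolution see \cite{BMO,ABM,SZZ}. For $W=\mathfrak S_n$, the quantum connection of $\X$ is that of the Hilbert scheme of points in the plane \cite{OP,BG}. Smirnov \cite{Sm} computed its monodromy using the elliptic stable envelopes of \cite{AO}.

All of these works use a symplectic resolution, together with its large radius limit or its stable envelopes. For irreducible $W$, the variety $V/W$ has such a resolution only for the symmetric groups, the groups $G(\ell,1,n)$ and $G_4$, see \cite{Be}. For all other groups, for instance the Weyl groups of types $D_n$ with $n\geqslant4$, $E$, $F$ and $G$, Theorem \ref{Thm:main} appears to be the first result of its kind.

Several ideas below come from elsewhere. The interaction of wall-crossing bimodules with standard modules in characteristic $p$ was studied for resolutions in \cite{L2}. Reordering an exceptional set by mutations is a technique of \cite{Bz}. Equivariant structures were obtained from rigidity in Vologodsky's appendix to \cite{BF}. The principle that Stokes data of quantum cohomology change by mutations is due to Dubrovin \cite{Du}, see also \cite{GGI}.

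\subsection{Ideas of the proof and the content}
The sheaves $t^m\OCat_\h\otimes\lambda$ form an exceptional collection. Assign to such a sheaf the affine function $c_\lambda+m$. As $c$ crosses a wall, some of these functions change their order, and the collection can be mutated accordingly. The resulting collections are our substitute for stable envelopes. They are constructed in Section \ref{S_exc}.

In characteristic $p$, the graded Verma modules of $\bar H_c$ are ordered by the same functions, evaluated at $c/p$. In Section \ref{S_wc} we deduce from Losev's description of Ringel duality that the wall-crossing functors perform exactly these mutations. This proves (1).

In Section \ref{S_qc} we use the quantum Riemann--Roch theorem to find the asymptotics of the flat sections as $a\to\infty$. It follows that they solve a Riemann--Hilbert problem whose jump matrix is the Euler form of the collection. In Section \ref{S_mon} we show that continuing the solution across a wall again performs the mutation. This proves (2) and (3). Section \ref{S_open} lists two questions that we do not answer.

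\section{Exceptional collections}\label{S_exc}
\subsection{Standard objects}
Let $A=\F[V]\#W=S(\h^*\oplus\h)\#W$, where $\h^*$ has bidegree $(1,1)$ and $\h$ has bidegree $(-1,0)$. Then $\D$ is the bounded derived category of finitely generated bigraded $A$-modules. The shifts $t$ and $q$ raise the first and the second degree by one.

Let $\D_\h\subset\D$ consist of the complexes on whose cohomology $\h\subset A$ acts nilpotently. For $X,Y\in\D_\h$, we write $\RHom(X,Y)$ for the complex of morphisms preserving the first degree. It is graded by the second degree and has finite dimensional cohomology.

Let $I=\Irr W\times\Z$. For $i=(\lambda,m)\in I$, set
$$\Delta_i=t^mS(\h^*)\otimes\lambda\in\D_\h,\qquad f_i(c)=c_\lambda+m.$$
Filtering by powers of $\h$, we obtain:
\begin{equation}\label{eq:resol}
\begin{gathered}\text{every module in $\D_\h$ has a finite filtration whose quotients}\\ \text{have finite resolutions by sums of the modules $q^k\Delta_i$.}\end{gathered}
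\end{equation}

A \emph{collection} is a family $X=(X_i)_{i\in I}$ in $\D_\h$ such that $X_{(\lambda,m+1)}=tX_{(\lambda,m)}$ and the objects $q^kX_i$ generate $\D_\h$. It is \emph{exceptional} on an open convex set $C\subset\param_\R$ if
$$\RHom(X_i,X_j)=\F^{\delta_{ij}}\quad\text{whenever }f_i(c)\leqslant f_j(c)\text{ for some }c\in C.$$

The complex $\RHom(\Delta_{(\lambda,m)},M)$ is the part of first degree $m$ in the Koszul complex $\Hom_W(\lambda,\bigwedge^\bullet\h^*\otimes M)$. It involves only the components of $M$ of first degree at most $m$. Hence $\Delta=(\Delta_i)$ is exceptional on the polytope
$$C^+=\{c\in\param_\R:|c_\lambda-c_\mu|<1\text{ for all }\lambda,\mu\},$$
which contains both $0$ and $C_0$.

\subsection{Mutations}\label{SS_mut}
Let $C,C'$ be adjacent alcoves and $c_0$ a generic point of their common wall. Write $i\sim j$ if $f_i(c_0)=f_j(c_0)$. The equivalence classes are finite, and we call them \emph{levels}. On passing from $C$ to $C'$, the order of the functions $f_i$ is reversed inside each level and is otherwise unchanged.

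Suppose $X$ is exceptional on $C$. Its \emph{mutation} $X'$ is obtained by replacing the objects of each level with the dual exceptional collection \cite{BK}. Thus $X'_i$ is the unique object such that
\begin{equation}\label{eq:mut}
X_i'\in\langle q^kX_j: j\sim i\rangle,\qquad \RHom(X_j,X_i')=\F^{\delta_{ij}}\ \text{ for }j\sim i,
\end{equation}
where the brackets denote the triangulated envelope. The dual collection is exceptional for the opposite order and generates the same subcategory. So $X'$ is exceptional on $C'$. Mutation is invertible. It commutes with equivalences, with forgetting the second grading, and with shifting the members of a collection by powers of $q$.

Let $\gamma$ be a path in $\param^\circ$ from an alcove $C$ to $c_*$. Up to homotopy, it is a product of counterclockwise half-turns and their inverses. Start with $\Delta$ and go backwards along $\gamma$, applying a mutation for each half-turn and an inverse mutation for each inverse half-turn. We obtain a collection $X^\gamma$ exceptional on $C$.

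\begin{Lem}\label{Lem:homotopy}
The collection $X^\gamma$ depends only on the homotopy class of $\gamma$. The closed galleries generate $\Pi$.
\end{Lem}
\begin{proof}
By \cite{Sa}, the half-turns generate the fundamental groupoid of $\param^\circ$. The relations come from faces of codimension two: the two minimal galleries joining opposite alcoves around such a face give the same path.

Group the indices according to the value of $f_i$ at a generic point of the face. Along either gallery, mutations take place inside these groups, and any two members of a group with $f_i\neq f_j$ exchange their order exactly once. By the braid relations for mutations \cite{BK}, either gallery replaces each group with its dual collection. This proves the first claim.

The half-turns form a strongly connected oriented graph on the set of alcoves modulo $\Lambda$. The fundamental group of such a graph is generated by the oriented cycles through the base vertex. This proves the second claim.
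\end{proof}

\subsection{Euler forms}\label{SS_Euler}
All matrices below are indexed by $\Irr W$. They act on class functions through the basis $\phi_\lambda$, and a class function acts by pointwise multiplication. We write $B^\dagger$ for the transpose of $B$ with $t$ and $q$ inverted.

For a collection $X$, define $B_X\in\operatorname{GL}(\Z[t^{\pm1},q^{\pm1}])$ and $E_X$ by
$$[X_{(\mu,0)}]=\sum_\lambda (B_X)_{\lambda\mu}[\Delta_{(\lambda,0)}],\qquad
(E_X)_{\lambda\mu}=\sum_{m\in\Z}t^m\operatorname{eu}\RHom(X_{(\lambda,m)},X_{(\mu,0)}),$$
where $\operatorname{eu}$ is the Euler characteristic graded by $q$. The Koszul complex shows that $E:=E_\Delta$ is multiplication by
$$E(g)=\frac{\det_\h(1-tg)}{\det_\h(1-tqg)}.$$
By sesquilinearity, $E_X=B_X^\dagger EB_X$. We divide by the scalar $E(1)$ and set
$$G=E/E(1),\qquad G_X=B_X^\dagger GB_X.$$
Transposition replaces $g$ with $g^{-1}$, so $E^\dagger=q^nE$. Therefore $G_X^\dagger=G_X$ as rational functions.

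Expand a matrix at $t=0$. If $t^m$ occurs in the entry $(\lambda,\mu)$, we call the affine function $m+c_\lambda-c_\mu$ an \emph{exponent} of the matrix. Exponents add under multiplication.

\begin{Lem}\label{Lem:Euler}
Let $X$ be obtained from $\Delta$ along a gallery ending at $C$. Let $C',c_0,X'$ be as in Section \ref{SS_mut}, and set $P=B_X^{-1}B_{X'}$.
\begin{enumerate}
\item The exponents of $G_X-1$ are positive on $C$.
\item The exponents of $P^{\pm1}-1$ are positive on $C$ and vanish at $c_0$. The exponents of $G_XP-1$ are positive at $c_0$.
\item At $q=1$ we have $B_X=G_X=1$.
\end{enumerate}
\end{Lem}
\begin{proof}
Since $X$ is exceptional on $C$, the exponents of $E_X-1$ are positive there. As $E(1)=1+O(t)$, this gives (1). Let $E_X^0$ be the sum of the terms of $E_X$ whose exponents vanish at $c_0$. Then $E^0_X-1$ is nilpotent, and the remaining exponents of $E_X$ are positive at $c_0$. Condition \eqref{eq:mut} gives
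\begin{equation}\label{eq:P}
P=(E_X^0)^{-1},
\end{equation}
and (2) follows. Since $E=1$ at $q=1$, we get (3) from \eqref{eq:P} by induction on the length of the gallery.
\end{proof}

\section{Wall-crossing functors}\label{S_wc}
\subsection{Main result}
Let $Z=\F[V]^W$, and let $U\subset V/W$ be the image of the locus where $W$ acts freely. The complement of $U$ has codimension at least two, and $A$ is an Azumaya algebra over $U$. For a character $\chi$ of $W$, let $A_\chi$ be the regular bimodule twisted on one side by $w\mapsto\chi(w)w$.

Let $\G$ be the group of isomorphism classes of invertible complexes of bigraded $A$-bimodules whose restriction to $U$ is isomorphic to that of $(tq)^kA_\chi$ for some $k$ and $\chi$. We view its elements as autoequivalences of $\D$. The two actions of $Z$ on such a complex give the same elements in its endomorphism algebra $A^{opp}$, because they agree over $U$. Hence $\G$ preserves $\D_\h$.

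\begin{Thm}\label{Thm:wc}
Let $p\equiv1\pmod{|W|}$ be sufficiently large, and let $\gamma\in\Pi$ be given by a path from $c_*+\psi$ to $c_*$. There is a unique $\Phi_\gamma\in\G$ such that
\begin{equation}\label{eq:represents}
X^\gamma_{(\lambda,m)}\cong q^{d_\lambda}\Phi_\gamma\big(\Delta_{(\lambda,m+\psi_\lambda)}\big)
\end{equation}
for some integers $d_\lambda$. The map $\gamma\mapsto\Phi_\gamma$ is a homomorphism. If $\gamma$ comes from a closed gallery, then $\Phi_\gamma$ lifts the composition of wall-crossing functors along it, in the sense of Section \ref{SS_lift}.
\end{Thm}

\subsection{Bimodules in characteristic zero}
Let $\delta\in\C[\h]^W$ be the discriminant, so that $H_c[\delta^{-1}]=D(\h^{reg})\#W$. Let $c\in\param$, $\psi\in\Lambda$ and $c'=c+\psi$. By \cite[Lemma 4.9]{L1}, there is a unique simple Harish-Chandra $H_c$-$H_{c'}$-bimodule $\B$ such that $\B[\delta^{-1}]$ is the regular bimodule. We write $\Delta_c(\lambda)$ and $\nabla_c(\lambda)$ for the standard and costandard objects of $\OCat_c$.

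\begin{Prop}[Losev]\label{Prop:char0}
Assume one of the following.
\begin{itemize}
\item[(a)] The category $\OCat_c$ is semisimple.
\item[(b)] The parameters $c,c'$ are spherical and lie in opposite open chambers.
\end{itemize}
Then $\B\otimes^L_{H_{c'}}\bullet$ is an equivalence $D^b(H_{c'}\text{\rm-mod})\to D^b(H_c\text{\rm-mod})$. It sends $\Delta_{c'}(\lambda)$ to $\nabla_c(\lambda)$.
\end{Prop}
\begin{proof}
Case (b) is \cite[Theorem 4.1, Corollary 4.14]{L1}, together with Step 2 in the proof of \cite[Proposition 5.3]{L1}.

Condition (a) is equivalent to the semisimplicity of the Hecke algebra and to the simplicity of $H_c$, see \cite[Theorem 6.6]{BC}. So all algebras with parameters in $c+\param_\Z$ are simple. By the proof of \cite[Corollary 3.5]{L1}, the shift bimodules between them are Morita equivalences, and $\B$ is a product of such. It intertwines the KZ functors. It preserves the labels because the KZ twist of $\psi$ is trivial.
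\end{proof}

Condition (a) holds if $c\in\param^\circ$, by the description of the highest weight order. It also holds if $c\in\Lambda$, since the Hecke algebra is then $\C W$.

\subsection{Reduction modulo $p$}
Grade the Cherednik algebras by $\deg\h^*=1$, $\deg\h=-1$. Let $\Delta_c(\lambda)\langle d\rangle$ be the Verma module with lowest degree $d$. For $c\in\Lambda$ and $i=(\lambda,m)$, let
$$\bar\Delta_{c,i}=\Delta_c(\lambda)\langle c_\lambda+pm\rangle$$
be the corresponding graded $\bar H_c$-module. Its lowest degree is $pf_i(c/p)$.

A \emph{link} from $c'$ to $c$ is a graded $\bar H_c$-$\bar H_{c'}$-bimodule $\bar\B$ that gives a derived equivalence and becomes the regular bimodule after inverting $\delta$. We use two kinds of links.
\begin{itemize}
\item A \emph{translation} sends $\bar\Delta_{c',i}$ to $\bar\Delta_{c,i}$ for every $i$.
\item A \emph{wall-crossing} from an alcove $C'$ to an adjacent alcove $C$ is a link with $c'/p\in C'$ and $c/p\in C$, such that $X_i=\bar\Delta_{c,i}$ and $X_i'=\bar\B\otimes^L\bar\Delta_{c',i}$ satisfy \eqref{eq:mut}, with $q$ omitted.
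\end{itemize}

\begin{Prop}\label{Prop:links}
Let $p$ be sufficiently large, and let $C_0,\ldots,C_r=C_0+\psi$ be any closed gallery. There is a chain of links leading from $p\psi$ to $0$ that consists of translations and of wall-crossings from $C_r$ to $C_{r-1}$, \ldots, from $C_1$ to $C_0$, in this order. All these links are reductions of bimodules from Proposition \ref{Prop:char0}.
\end{Prop}
\begin{proof}
Choose a finitely generated subring $O$ of a number field over which $W$, its representations and the parameters in $\Lambda$ are defined, with $|W|$ invertible. Let $\param_O$ be the affine space $\Lambda\otimes O$ over $O$.

{\it Step 1}. Let $c$, $c'=c+\psi'$ and $\B$ be as in Proposition \ref{Prop:char0}. The commutator with the Euler element $h$ defines a $\Z$-grading on $\B$, as one sees inside $\B[\delta^{-1}]$. Set
$$Y_\lambda=\B\otimes^L\Delta_{c'}(\lambda)\langle\psi'_\lambda\rangle.$$
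This is $\nabla_c(\lambda)$, graded by the eigenvalues of $h-n/2-c_\lambda$. In case (a) it equals $\Delta_c(\lambda)\langle0\rangle$. In both cases, the highest weight structure on $\OCat_c$ gives:
\begin{itemize}
\item[($*$)] $Y_\lambda$ lies in the triangulated envelope of the modules $\Delta_c(\mu)\langle c_\mu-c_\lambda\rangle$ with $c_\mu-c_\lambda\in\Z$. The graded $\RHom$ from such a module to $Y_\lambda$ is $\C^{\delta_{\lambda\mu}}$.
\end{itemize}

The bimodule $\B$ is finitely generated on either side. So ($*$), the description of $\B[\delta^{-1}]$, and the invertibility of the adjunction morphisms are finitely many statements about finite complexes of finitely generated modules. By generic freeness, they hold over a finitely generated $O$-subalgebra $R\subset\C$ containing the coordinates of $c$, and they survive every specialization $R\to\F$. The image $\mathcal V_c$ of $\operatorname{Spec}R$ in $\param_O$ is constructible and contains the point underlying $c$. Every $\F$-point of $\mathcal V_c$ lifts to $\operatorname{Spec}R$ and so carries a link with the reductions of these properties.

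{\it Step 2}. Fix a finite symmetric generating set $\Sigma\subset\Lambda$ and let $\psi'\in\Sigma$. The scheme $\param_O$ is covered by the sets $\mathcal V_c$ with $c\in\param^\circ$, the hyperplanes of our arrangement, and the fibers over the closed points of $\operatorname{Spec}O$. The constructible topology is compact, so finitely many of these sets suffice.

Define the \emph{depth} of $c\in\param_\R$ as the minimum of $|c_\lambda-c_\mu-pk|$ over $k\in\Z$ and the nonzero functions $c_\lambda-c_\mu$. We conclude that there is $n_0$ with the following property. For large $p$, every $c\in\Lambda$ of depth greater than $n_0$ admits a translation from $c+\psi'$ to $c$, for all $\psi'\in\Sigma$.

The points of $pC$ of depth greater than a given number form a convex set. A segment between two points of $\Lambda$ can be followed, within a bounded distance, by a path with steps in $\Sigma$. So there is $n_1$, independent of $p$, such that any two points of $\Lambda\cap pC$ of depth greater than $n_1$ are joined by translations.

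{\it Step 3}. We construct a wall-crossing from $C'$ to $C$. Write the wall as $\alpha=\nu$, where $\alpha$ is linear, $\alpha(\Lambda)=\Z$, $\nu\in\Q$ and $\alpha>\nu$ on $C$. There are finitely many possibilities for $p\nu$ modulo $\Z$, so we may fix this class.

Choose $k\in-p\nu+\Z$ and $\psi'\in\Lambda$, independent of $p$, with $k>n_1$ and $k+\alpha(\psi')<-n_1$. By \cite[Corollary 3.5]{L1}, the spherical parameters contain a nonempty Zariski open subset of $\param$. So we can also arrange that $b$ and $b+\psi'$ are spherical for a Weil generic point $b$ of the hyperplane $\alpha=k$. These two points lie in opposite open chambers. Thus Step 1 applies to $b$. For large $p$, the set $\mathcal V_b$ contains all $\F$-points of the hyperplane $\alpha=k$ outside a hypersurface of bounded degree.

Consider the points $c\in\Lambda$ with $\alpha(c)=p\nu+k$ and with $c/p$ in a fixed small neighborhood of a generic point $c_0$ of the wall. They reduce to points of $\alpha=k$. They contain a box, in a translate of $\Lambda\cap\ker\alpha$, whose sides grow linearly in $p$. A nonzero polynomial of bounded degree cannot vanish on such a box, so we can choose $c$ with reduction in $\mathcal V_b$. Set $c'=c+\psi'$. For large $p$, the points $c\in pC$ and $c'\in pC'$ have depth greater than $n_1$.

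We check that the link $\bar\B$ from Step 1 is a wall-crossing. The number $b_\mu-b_\lambda$ is an integer exactly when the function $c_\mu-c_\lambda$ equals $l\alpha$ with $lk\in\Z$. Here $l\in\Z$, and for large $p$ the last condition is equivalent to $l\nu\in\Z$. For such $\mu$,
$$c_\lambda+pm+lk=c_\mu+p(m-l\nu).$$
So, after a shift by $c_\lambda+pm$, statement ($*$) describes $\bar\B\otimes^L\bar\Delta_{c',(\lambda,m)}$ in terms of the modules $\bar\Delta_{c,(\mu,m-l\nu)}$. The indices $(\mu,m-l\nu)$ form precisely the level of $(\lambda,m)$. Hence ($*$) becomes \eqref{eq:mut}.

{\it Step 4}. Fix $c^1\in\Lambda$, independent of $p$, that lies in $pC_0$ and has depth greater than $n_1$ for all large $p$. Fix a path from $0$ to $c^1$ with steps in $\Sigma$. Its finitely many vertices satisfy (a). So, for large $p$, Step 1 joins $0$ and $c^1$ by translations in both directions.

Shifting parameters by $p\Lambda$ does not change the algebras. Hence $p\psi$ and $c^1+p\psi$ are joined as well, and only finitely many pairs $C,C'$ have to be treated in Step 3. It remains to connect the pieces by Step 2.
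\end{proof}

\subsection{Splitting}\label{SS_split}
Fix a chain as in Proposition \ref{Prop:links}. The derived tensor product of its links is a graded two-sided tilting complex $\mathsf T$ over $\bar H_0=\bar H_{p\psi}$. We now move it to $A$.

The center of $D(\h)$ is the algebra of functions on the Frobenius twist of $V$. Since $p\equiv1\pmod{|W|}$, we may identify it $W$-equivariantly with $\F[V]$, with degrees multiplied by $p$. This identifies the center of $\bar H_0$ with $Z$. The localization $\mathsf T[\delta^{-1}]$ is the regular bimodule, and $\bar H_0$ embeds into its localization. Therefore the isomorphism $\bar H_0^{opp}\cong\End(\mathsf T)$ is $Z$-linear.

In this section and the next, ``graded'' refers to the first degree, and $\End$ and $\Hom$ are summed over all shifts of degree. Let $Z_0$ be the degree zero part of $Z$, and let a hat denote the tensor product over $Z_0$ with its completion at the origin. Thus $\hat A=\bigoplus_k\prod_jA_{k,j}$. The graded ring $\hat Z$ has a unique maximal graded ideal, so the graded Nakayama lemma applies. Completion does not change modules on which $\h$ acts nilpotently, or $\operatorname{Ext}$ groups between them.

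The fiber of the Azumaya algebra $D(\h)$ at the origin is the endomorphism algebra of $\F[x_1,\ldots,x_n]/(x_1^p,\ldots,x_n^p)$. The projector onto the constants lifts to a $W$-invariant idempotent $\varepsilon$ of degree zero in the completion of $D(\h)$. It has rank one, so $M\mapsto\varepsilon M$ is a graded Morita equivalence from $\hat{\bar H}_0$ to $\varepsilon\hat{\bar H}_0\varepsilon=\hat A$. It sends $\bar\Delta_{0,i}$ to $\Delta_i$, with degrees multiplied by $p$.

Let $T=\varepsilon\hat{\mathsf T}\varepsilon$. This is a graded tilting complex of left $\hat A$-modules, equipped with a graded $\hat Z$-linear isomorphism $\hat A^{opp}\cong\End(T)$. The complex $T[\delta^{-1}]$ is concentrated in cohomological degree zero.

Let $\gamma$ be the path of our gallery. By induction along the chain, $\mathsf T$ sends the modules $\bar\Delta_{p\psi,i}$ to the iterated mutation of the modules $\bar\Delta_{0,i}$. Also $\bar\Delta_{p\psi,(\lambda,m)}=\bar\Delta_{0,(\lambda,m+\psi_\lambda)}$. Hence
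\begin{equation}\label{eq:T}
\bigoplus_l\Hom\big(T,X^\gamma_{(\lambda,m)}[l]\big)=\Delta_{(\lambda,m+\psi_\lambda)}
\end{equation}
as graded $\hat A$-modules, and only $l=0$ contributes.

The complex $T$ splits according to degrees modulo $p$. By \eqref{eq:T}, a summand with nonzero residue corresponds to an idempotent of $\hat A$ that kills every $\Delta_i$, so it is zero. Thus we may divide all degrees by $p$.

\subsection{Equivariant lifts}\label{SS_lift}
We say that $\Phi\in\G$ \emph{lifts} the composition of the links if its tilting compl	ex becomes isomorphic to $T$ after completing and forgetting the second grading, compatibly with the right actions of $\hat A$.

\begin{Prop}\label{Prop:lift}
A lift exists.
\end{Prop}
\begin{proof}
Primitive idempotents of $\F W$ give a decomposition $T\cong\bigoplus_\lambda T_\lambda^{\oplus\dim\lambda}$. Represent each $T_\lambda$ by a bounded complex of finitely generated graded projective modules.

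{\it Step 1}. The algebra $A$ is free over $Z'=\F[\h]^W\otimes\F[\h^*]^W$. Let $\mathfrak m\subset Z'$ be the augmentation ideal, $\underline A=A/\mathfrak mA$ and $\underline T=T_\lambda/\mathfrak mT_\lambda$. The endomorphism complex of $T_\lambda$ is bounded, flat over $Z'$, and exact in positive cohomological degrees. So the endomorphism complex of $\underline T$ is exact in positive degrees as well. We claim that $\underline T$ admits a bigrading.

Choose bigradings on its terms. Let $\mathsf G$ be the product of their groups of graded automorphisms. The second grading gives an action of $\mathsf G\rtimes\Gm$ on the scheme of all graded differentials on these terms. Since $H^1$ of the endomorphism complex vanishes, the tangent space to this scheme at the given differential $\partial$ is spanned by $\operatorname{Lie}\mathsf G$. So the $\mathsf G$-orbit of $\partial$ is open, and therefore the stabilizer of $\partial$ in $\mathsf G\rtimes\Gm$ surjects onto $\Gm$.

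The kernel of this surjection is the group of units in the algebra of graded chain endomorphisms of $\underline T$. It is smooth and connected. So a maximal torus of the stabilizer maps onto $\Gm$ with a torus as its kernel, and this map has a section. The section is a second grading on $\underline T$, compatible with that on $\underline A$.

{\it Step 2}. Lift this bigraded complex successively modulo the powers of $\mathfrak m$. The obstructions lie in $H^2$ of the endomorphism complex of $\underline T$, tensored with $\mathfrak m^k/\mathfrak m^{k+1}$, so they vanish. The bigraded components of $A$ are finite dimensional, so we obtain a bigraded perfect complex $\tilde T_\lambda$ over $A$. In the same way, the vanishing of $H^1$ lifts the identity of $\underline T$ to a graded isomorphism between the completion of $\tilde T_\lambda$ and $T_\lambda$.

Completion is faithfully flat on bigraded modules. Hence $\tilde T=\bigoplus\tilde T_\lambda^{\oplus\dim\lambda}$ is a tilting complex, and $\End(\tilde T)$ is a reflexive $Z$-module.

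{\it Step 3}. A tilting complex over an Azumaya algebra is locally a shifted projective module, by the case of local algebras \cite[Theorem 2.11]{RZ}. Since $U$ is connected and $T[\delta^{-1}]$ sits in cohomological degree zero, $\tilde T|_U$ is a vector bundle in degree zero. Set $M_\lambda=\Gamma(U,\tilde T_\lambda)$ and $M=\Gamma(U,\tilde T)$. By reflexivity, $\End(\tilde T)=\End_A(M)$.

The completion $\hat M$ is a $\hat Z$-central $\hat A$-bimodule that is invertible over $U$. So over $U$ it is the tensor product of $\hat A$ with a graded line bundle. The pullback of this line bundle to the free locus extends to the completion of $V$, which is regular. The extension is free by the graded Nakayama lemma, and $W$ acts on a generator by a character. Therefore $\hat M\cong t^k\hat A_\chi$ as graded bimodules, for some $k$ and $\chi$.

In particular, every $M_\lambda$ is an indecomposable bigraded projective module. After shifting each $\tilde T_\lambda$ by a power of $q$, we get an isomorphism $M\cong(tq)^kA_\chi$ of bigraded left modules. The right action of $A$ now gives a bigraded isomorphism $A^{opp}\cong\End(\tilde T)$.

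We have obtained two isomorphisms of left modules $\hat M\cong t^k\hat A_\chi$. They differ by an automorphism of $\hat M$, that is, by an automorphism of $T$. Use it to correct the identification of the completion of $\tilde T$ with $T$. The two right actions of $\hat A$ then agree. By \cite{Ri,Ke}, the complex $\tilde T$ with its right action comes from an invertible complex of bigraded bimodules. This complex lies in $\G$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:wc}}
We start with uniqueness. Suppose $\Phi\in\G$ preserves each $\Delta_i$ up to a power of $q$. By \eqref{eq:resol}, both $\Phi$ and $\Phi^{-1}$ are right $t$-exact on $\D_\h$, so both are $t$-exact there. Thus the tilting complex of $\Phi$ has morphisms to the simple bigraded modules only in cohomological degree zero, and so it is a projective module. It then equals its sections over $U$, which form a bimodule $(tq)^kA_\chi$. Applying $\Phi$ to $\Delta_{(\operatorname{triv},0)}$, we see that $k=0$ and $\chi=1$. So $\Phi$ is the identity.

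Next let $\gamma$ come from a closed gallery, and let $\Phi$ be the lift from Proposition \ref{Prop:lift}. By \eqref{eq:T}, the object $\Phi^{-1}X^\gamma_{(\lambda,m)}$ is a bigraded module that becomes $\Delta_{(\lambda,m+\psi_\lambda)}$ after forgetting the second grading. Its lowest graded component is irreducible over $W$ and generates it. So it is $\Delta_{(\lambda,m+\psi_\lambda)}$ shifted by a power of $q$, which is \eqref{eq:represents}.

Finally, mutations commute with equivalences and with shifts by $q$, and $f_{(\lambda,m)}(c+\psi)=f_{(\lambda,m+\psi_\lambda)}(c)$. So if $\Phi$ and $\Phi'$ satisfy \eqref{eq:represents} for $\gamma$ and $\gamma'$, then $\Phi\Phi'$ satisfies it for $\gamma\gamma'$, and $\Phi^{-1}$ for $\gamma^{-1}$. By Lemma \ref{Lem:homotopy}, $\Phi_\gamma$ exists for all $\gamma\in\Pi$, and $\gamma\mapsto\Phi_\gamma$ is a homomorphism. This proves Theorem \ref{Thm:wc}, and with it (1) of Theorem \ref{Thm:main}. \qed

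\medskip
We record what this says in $K$-theory. Let $[\Phi]$ be the matrix of $\Phi$ in the basis $[\Delta_{(\lambda,0)}]$. Let $\Omega(c)$ be the diagonal matrix with entries $c_\lambda$. Let $\rho$ be the row vector $(\dim\lambda)_\lambda$, which acts on class functions by evaluation at $1$.

\begin{Cor}\label{Cor:K}
For $\gamma$ as in Theorem \ref{Thm:wc} and $\mathbf d=\operatorname{diag}(d_\lambda)$, we have
$$B_{X^\gamma}=[\Phi_\gamma]\,t^{\Omega(\psi)}q^{\mathbf d},\qquad [\Phi_\gamma]^\dagger G[\Phi_\gamma]=G,\qquad \rho[\Phi_\gamma]\big|_{tq=1}=\rho.$$
\end{Cor}
\begin{proof}
The first equality is \eqref{eq:represents}. The second holds because $\Phi_\gamma$ preserves the Euler form. For $F\in\D_\h$, the value of $\rho[F]$ at $tq=1$ is the multiplicity of $F$ at the generic point of $\h\subset V$, graded by the subtorus of $\T$ that fixes $\h$. This point lies over $U$, where $\Phi_\gamma$ is a twist by $\chi$ and a power of $tq$. Such a twist preserves the multiplicity.
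\end{proof}

\section{The quantum connection}\label{S_qc}
\subsection{Gamma factors}
Put $n_g=\dim\h^g$ and write $\theta_j=\theta_j(g)$. We use three class functions:
\begin{gather*}
\sigma(g)=a^{n_g}\exp\Big(-\pi\ii\sum_j\theta_j\Big),\\
\Gamma_-(g)=\prod_{j=1}^n\frac{\Gamma(1-\theta_j-a+\hbar)\,\Gamma(1-a)}{\Gamma(1-\theta_j-a)\,\Gamma(1-a+\hbar)},\qquad
\Gamma_+(g)=\prod_{j=1}^n\frac{\Gamma(\theta_j+a)\,\Gamma(a-\hbar)}{\Gamma(\theta_j+a-\hbar)\,\Gamma(a)}.
\end{gather*}
We also set $Y=\sigma^{-1}L\sigma$, regarded as a series in $c$ by \eqref{eq:u}.

The class of $\Delta_{(\lambda,0)}$ is $\lambda\otimes\sum_k(-t)^{-k}\bigwedge^k\h$. We have
$$\widehat\Gamma(g)=a^{n_g}\prod_j\Gamma(1-\theta_j-a+\hbar)\,\Gamma(\theta_j+a).$$
Apply the identity $1-e^{-2\pi\ii y}=2\pi\ii e^{-\pi\ii y}/(\Gamma(y)\Gamma(1-y))$ with $y=\theta_j+a$. It gives
\begin{equation}\label{eq:framing}
\fs(\Delta_{(\lambda,0)})=\varkappa(a,\hbar)\,\sigma Y\Gamma_-\phi_\lambda,
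\end{equation}
where $\varkappa$ is a nonzero scalar function independent of $\lambda$ and $c$. The same reflection formula gives
\begin{equation}\label{eq:reflection}
\Gamma_-=\Gamma_+G.
\end{equation}

Expand $\Gamma_\pm$ in powers of $\hbar$. The coefficients are polynomials in polygamma functions. Those of $\Gamma_-$ are holomorphic for $\operatorname{Re}a<1/|W|$, and those of $\Gamma_+$ for $\operatorname{Re}a>0$. With $\mathsf B_m$ the Bernoulli polynomials, define a series in $\hbar/a$ and $z/a$ by
\begin{multline*}
\Gamma_\infty(z)(g)=\prod_j\Big(1-\frac\hbar a\Big)^{-\theta_j}\\
\times\exp\sum_{m\geqslant2}\frac{\mathsf B_m(\theta_j)-\mathsf B_m(0)}{m(m-1)}z^{m-1}\big((\hbar-a)^{1-m}-(-a)^{1-m}\big).
\end{multline*}
By Stirling's formula and $\mathsf B_m(1-\theta)=(-1)^m\mathsf B_m(\theta)$, the series $\Gamma_\infty(1)$ is the asymptotic expansion of both $\Gamma_-$ and $\Gamma_+$ as $a\to\infty$. This holds for each coefficient in $\hbar$, uniformly in the respective half-planes.

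\subsection{Asymptotics of the fundamental solution}
\begin{Prop}\label{Prop:GW}
Let $z=1$, and interpret $t^{\Omega(c)}$ as $e^{2\pi\ii a\Omega(c)}$.
\begin{enumerate}
\item We have $dY=(2\pi\ii a\,d\Omega+\hbar Q)Y$, where $Q$ is a formal matrix $1$-form on $\param$ independent of $a$ and $\hbar$. In particular, $Y\in\Mat(\C[a,\hbar])[[c]]$.
\item At $a=\hbar$ we have $\rho Y=\rho$.
\item We have $Y\Gamma_\infty(1)t^{-\Omega(c)}\in N+a^{-1}\Mat(\C[\hbar][[a^{-1}]])[[c]]$, where $N$ is an invertible diagonal matrix independent of $a$.
\end{enumerate}
\end{Prop}
\begin{proof}
Put $\tau=\hbar-a$, and let $1_g$ be the indicator function of the class of $g$. The Poincar\'e pairing is
$$(\phi,\phi')=\frac1{|W|}\sum_g\frac{\phi(g)\phi'(g^{-1})}{(a\tau)^{n_g}}.$$

{\it Step 1}. Let $\xi$ be a class supported on $S$. We claim that the entries of $\sigma^{-1}(\xi\star_u)\sigma$ are linear forms in $a,\hbar$. Up to constants, they are the pairings $(\xi\star_ua^{n_g}1_g,\tau^{n_{g'}}1_{g'})$. The age of $g$ on $V$ is $n-n_g$, so these pairings are homogeneous of degree one.

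By localization, their Taylor coefficients are integrals over moduli of stable maps to $BW$. The integrand is a constant multiple of
$$a^{n_g}\tau^{n_{g'}}\,e_\T(R^1\pi_*V)/e_\T(R^0\pi_*V),$$
where $\pi$ is the universal curve. On a connected component, $R^0\pi_*\h$ and $R^0\pi_*\h^*$ are flat bundles. Their common rank $r$ is the dimension of the invariants of the monodromy group, so $r\leqslant n_g,n_{g'}$. The denominator is $(a\tau)^r$. Hence the integrals are polynomials, which proves the claim.

The unit of $\star_u$ is $1_1$. By the Frobenius property,
$$\rho\big(\sigma^{-1}(\xi\star_u\sigma\phi)\big)=|W|\tau^n(\sigma\phi,\xi)=\tau\sum_{s\in S}e^{-\pi\ii\theta_s}\phi(s)\xi(s^{-1}).$$
This vanishes at $a=\hbar$, and (2) follows.

{\it Step 2}. We use Tseng's quantum Riemann--Roch theorem \cite[Corollary 1]{T}, with the conventions of \cite[Theorem 4.1]{CCIT}. It says that Givental's cone of $\X$ is the image of the cone of $BW$ under $\mathsf D(-z)$, where
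$$\mathsf D(z)(g)=\prod_{(\tau',f)}(\tau')^{1/2-f}\exp\sum_{m\geqslant2}\frac{\mathsf B_m(f)}{m(m-1)}\Big(\frac z{\tau'}\Big)^{m-1}.$$
The product is over the same eigenlines as for $\widehat\Gamma$. Pair the eigenlines in $\h$ with the dual ones in $\h^*$, and choose the branch $\tau/a=e^{\pi\ii}(1-\hbar/a)$. Then $\mathsf D(z)$ is $\sigma\Gamma_\infty(z)$ times an invertible scalar power series in $z$.

Let $\mathcal H_+$ be the space of series without negative powers of $z$. The spaces $L(u,-z)^{-1}\mathcal H_+$ are tangent spaces to the cone of $\X$, see \cite[Appendix B]{CCIT}. The tangent spaces to the cone of $BW$ are $e^{-\upsilon/z}\mathcal H_+$, where $\upsilon$ is a class function acting by convolution \cite{JK}. Such an operator is diagonal in the basis $\phi_\lambda$. So there is a formal series $\upsilon(u)$ with $\upsilon(0)=0$ such that
$$R=Y(u,z)\,\Gamma_\infty(z)\,e^{\upsilon(u)/z}$$
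contains no negative powers of $z$.

{\it Step 3}. The vanishing of the coefficient of $z^{-1}$ in $R$ determines $\upsilon$ order by order in $u$, because $\Gamma_\infty(0)$ is invertible. By Step 1, the Taylor coefficients of $Y$ are polynomials in $a/z$ and $\hbar/z$. It follows that
$$\upsilon=a\upsilon_0+\hbar\upsilon_1+\hbar^2a^{-1}\upsilon_2+\cdots,\qquad R\in\Mat(\C[[\hbar/a,z/a]])[[u]],$$
where the $\upsilon_k$ depend only on $u$.

At $\hbar=0$ we have $\Gamma_\infty=1$, so $R-1$ involves only negative powers of $z$. Thus $R=1$ there, and $Y=e^{-a\upsilon_0/z}$. Consequently $\sigma^{-1}(du\,\star_u)\sigma=a\,d\upsilon_0$ at $\hbar=0$. Applying both sides to $1_1$, we find that $\upsilon_0$ is supported on $S$, with
$$\upsilon_0(s)=e^{\pi\ii\theta_s}u(s)=-2\pi\ii\,\frac{2c(s)}{\zeta_s-1}.$$
Here we used \eqref{eq:u} and $\zeta_s=e^{-2\pi\ii\theta_s}$. So $\upsilon_0$ acts on $\phi_\lambda$ by $-2\pi\ii c_\lambda$. Together with Step 1, this gives (1).

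At $z=1$ we now have $Y\Gamma_\infty t^{-\Omega}=Re^{-\upsilon+a\upsilon_0}$ and $R=1+O(a^{-1})$. This gives (3), with $N=e^{-\hbar\upsilon_1}$.
\end{proof}

\section{Monodromy}\label{S_mon}
Until the last step of Section \ref{SS_proof}, $\hbar$ is a formal variable. Statements about holomorphy, limits and continuation apply to each coefficient separately.

\subsection{A Riemann--Hilbert problem}
For a matrix $B$, write $\widetilde B=t^{\Omega(c)}Bt^{-\Omega(c)}$. A term of $B$ with exponent $\beta$ turns into a multiple of $t^{\beta(c)}=e^{2\pi\ii a\beta(c)}$. For $\kappa\in\R$, define
$$\ell_\kappa=\Big\{\frac1{2|W|}+(\ii-\kappa)y: y\in\R\Big\}\subset\C,\qquad c^\kappa=\operatorname{Re}c-\kappa\operatorname{Im}c\in\param_\R.$$
For $a\in\ell_\kappa$, the function $|t^{\beta(c)}|$ is a constant multiple of $e^{-2\pi y\beta(c^\kappa)}$.

For an open convex set $C\subset\param_\R$, let
$$\U_C=\{c\in\param: c^\kappa\in C\text{ for some }\kappa\}.$$
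This set is open and connected, being a union of open convex sets that contain $C$. As $C$ runs over the alcoves, the sets $\U_C$ cover $\param^\circ$ and are contained in it.

Let $X$ be obtained from $\Delta$ along a gallery ending at $C$. For $X=\Delta$, we also allow $C=C^+$.

\begin{Lem}\label{Lem:RH}
Suppose $c^\kappa\in C$. There is a unique pair $\Theta_-,\Theta_+$ of matrix power series in $\hbar$, meromorphic in $a$, with the following properties.
\begin{itemize}
\item[(i)] $\Theta_-=\Theta_+\widetilde{G_X}$.
\item[(ii)] $\Theta_-$ is holomorphic on the closed half-plane to the left of $\ell_\kappa$, and tends to $1$ there as $a\to\infty$. The same holds for $\Theta_+$ to the right of $\ell_\kappa$.
\end{itemize}
The pair is independent of $\kappa$ and holomorphic in $c\in\U_C$.
\end{Lem}
\begin{proof}
By Lemma \ref{Lem:Euler}(3), $\widetilde{G_X}=1+\sum_{k\geqslant1}\hbar^kJ_k$. The poles of $J_k$ lie in $|W|^{-1}\Z$. Fix a closed strip around $\ell_\kappa$ that avoids them. By Lemma \ref{Lem:Euler}(1), $J_k$ decays exponentially at the upper end of the strip. It also decays at the lower end, because $G_X^\dagger=G_X$. These estimates are locally uniform in $c$.

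Given two solutions, the ratio $\Theta'_-\Theta_-^{-1}=\Theta'_+\Theta_+^{-1}$ is entire and tends to $1$. So it equals $1$.

For existence, put $\Theta_{\pm,0}=1$. The coefficients of $\hbar^k$ must satisfy
$$\Theta_{-,k}-\Theta_{+,k}=F_k:=\sum_{j=1}^k\Theta_{+,k-j}J_j.$$
Assume that the earlier coefficients are holomorphic and bounded on the strip. Then $F_k$ is holomorphic there and decays exponentially. Define $\Theta_{-,k}(a)$ as $(2\pi\ii)^{-1}\int F_k(b)(b-a)^{-1}db$, taken upwards along the right edge of the strip. Define $\Theta_{+,k}(a)$ by the same integral along the left edge.

These functions tend to zero in their half-planes, and their difference is $F_k$ by Cauchy's formula. This relation extends both of them meromorphically and shows that they are bounded on the strip. They are holomorphic in $c$.

The numbers $\kappa$ with $c^\kappa\in C$ form an interval. In the two sectors between two of the corresponding lines, $\widetilde{G_X}$ has no poles and tends to $1$. So, given (i), condition (ii) for one line implies it for the other.
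\end{proof}

Define
\begin{equation}\label{eq:Psi}
\Psi_X(c)=N_X(c)\,\Theta_-\,t^{\Omega(c)}B_X^{-1},
\end{equation}
where $N_X(c)$ is the diagonal matrix, independent of $a$, determined by
\begin{equation}\label{eq:norm}
\rho\,\Psi_X\big|_{a=\hbar}=\rho.
\end{equation}
The substitution $a=\hbar$ makes sense because $0$ lies to the left of $\ell_\kappa$. After it, $\Theta_-t^\Omega B_X^{-1}$ is congruent to $1$ modulo $\hbar$. All entries of $\rho$ are nonzero, so $N_X$ exists and is unique. It is invertible and holomorphic on $\U_C$.

\begin{Lem}\label{Lem:origin}
The Taylor series of $\Psi_\Delta$ at $c=0$ is $Y\Gamma_-$.
\end{Lem}
\begin{proof}
Consider $Y\Gamma_\pm t^{-\Omega}$ as power series in $\hbar$ and $c$. By \eqref{eq:reflection}, they satisfy (i) for $X=\Delta$. By Proposition \ref{Prop:GW}(1), their coefficients are holomorphic in the half-planes bounded by $\ell_0$. By Proposition \ref{Prop:GW}(3) and the asymptotics of $\Gamma_\pm$, both tend to $N$.

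The Taylor series of $\Theta_\pm$ in $c$ also satisfy (i) and (ii), by the Cauchy estimates. The uniqueness argument from Lemma \ref{Lem:RH} gives $Y\Gamma_-=N\Theta_-t^\Omega$. Finally, $Y\Gamma_-$ satisfies \eqref{eq:norm}, by Proposition \ref{Prop:GW}(2) and $\Gamma_-(1)=1$. So $N=N_\Delta$.
\end{proof}

\subsection{Crossing a wall}
Let $C'$ be an alcove adjacent to $C$, and let $X'$ be the mutation of $X$.

\begin{Prop}\label{Prop:cross}
Let $c\in\param$. Suppose that, as $\kappa$ decreases through $\kappa_0$, the point $c^\kappa$ passes from $C$ to $C'$ through a generic point $c_0$ of their common wall. Then $\Psi_X(c)=\Psi_{X'}(c)$.
\end{Prop}
\begin{proof}
Choose $\kappa_-<\kappa_0<\kappa_+$ close to $\kappa_0$. Let $\Theta_\pm$ be the solution for $X$ and the line $\ell_{\kappa_+}$. With $P=B_X^{-1}B_{X'}$, set
$$\Theta'_-=\Theta_-\widetilde P,\qquad\Theta'_+=\Theta_+\big(\widetilde{P^\dagger}\big)^{-1}.$$
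Since $G_{X'}=P^\dagger G_XP$, this pair satisfies (i) for $X'$. We check (ii) for the line $\ell_{\kappa_-}$.

The lines $\ell_{\kappa_\pm}$ cut the plane into left, right, upper and lower closed sectors. The half-plane to the left of $\ell_{\kappa_+}$ is the union of the left and lower sectors. The half-plane to the left of $\ell_{\kappa_-}$ is the union of the left and upper sectors.

Let $\beta$ be an exponent of $P^{\pm1}-1$. By Lemma \ref{Lem:Euler}(2), $\beta(c^{\kappa_0})=0$ and $\beta(c^{\kappa_+})>0$. So $\operatorname{Im}\beta(c)<0$, and
$$\log|t^{\beta(c)}|=-2\pi\operatorname{Im}\beta(c)\,\big(\operatorname{Re}a+\kappa_0\operatorname{Im}a\big).$$
Thus $t^{\beta(c)}\to0$ in the left sector, and $t^{-\beta(c)}\to0$ in the right sector. Hence $\Theta'_-\to1$ in the left sector, and $\Theta_+'\to1$ in the right one.

In the upper sector, $\Theta_+\to1$, and we write
$$\Theta_-'=\Theta_+\widetilde{G_XP}.$$
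The exponents of $G_XP-1$ are positive at $c_0$. They are therefore positive at $c^\kappa$ for all $\kappa\in[\kappa_-,\kappa_+]$. So $\Theta'_-$ is holomorphic in this sector and tends to $1$. In the lower sector, $\Theta_-\to1$, and the same argument applies to
$$\Theta'_+=\Theta_-\big(\widetilde{(G_XP)^\dagger}\big)^{-1}.$$

So $\Theta'_\pm$ is the solution for $X'$. Since $\Theta'_-t^\Omega B_{X'}^{-1}=\Theta_-t^\Omega B_X^{-1}$, the proposition follows.
\end{proof}

\subsection{Proof of the main result}\label{SS_proof}
It remains to prove (2) and (3) of Theorem \ref{Thm:main}.

{\it Step 1}. The hypothesis of Proposition \ref{Prop:cross} is an open condition on $c$. Let $\beta$ be an equation of the wall that is positive on $C$. The hypothesis holds, with $\kappa_0=0$, if $\operatorname{Re}c$ is a generic point of the wall and $\operatorname{Im}\beta(c)<0$. So $\Psi_{X'}$ is the continuation of $\Psi_X$ along the clockwise half-turn from $C$ to $C'$.

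Let $\gamma$ be the path of a gallery ending at $C$, and let $X=X^\gamma$. By Lemma \ref{Lem:origin}, $\Psi_X$ is the continuation of $Y\Gamma_-$ along $\gamma^{-1}$. By Proposition \ref{Prop:GW}(1) and the identity theorem,
$$d\Psi_X\,\Psi_X^{-1}=2\pi\ii a\,d\Omega+\hbar Q_\gamma,$$
where $Q_\gamma$ is a holomorphic $1$-form on $\U_C$ that continues $Q$. Taking $X=\Delta$, we see that $Q$ itself converges and is holomorphic on $\U_{C^+}$.

{\it Step 2}. Suppose the gallery is closed, with $C=C_0+\psi$, and let $c\in\U_{C_0}$. By the first two equalities in Corollary \ref{Cor:K},
$$t^{\Omega(c+\psi)}G_Xt^{-\Omega(c+\psi)}=q^{-\mathbf d}\,t^{\Omega(c)}Gt^{-\Omega(c)}\,q^{\mathbf d}.$$
By uniqueness, the solution of the Riemann--Hilbert problem for $X$ at $c+\psi$ is the solution for $\Delta$ at $c$, conjugated by $q^{-\mathbf d}$. Substituting this into \eqref{eq:Psi}, we get
$$\Psi_X(c+\psi)[\Phi_\gamma]=N'\Psi_\Delta(c),$$
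where $N'$ is diagonal and independent of $a$. At $a=\hbar$ we have $tq=1$. So, by the third equality in Corollary \ref{Cor:K}, the left side satisfies \eqref{eq:norm}. Hence $N'=1$, and
\begin{equation}\label{eq:key}
\Psi_X(c+\psi)\,[\Phi_\gamma]=\Psi_\Delta(c).
\end{equation}
In particular, $Q_\gamma(c+\psi)=Q(c)$.

{\it Step 3}. Given two galleries ending at the same alcove $C$, extend both by the same sequence of alcoves back to $C_0$. By Step 2, both extensions lead to the form $Q$. Going backwards, the identity theorem shows that the two galleries give the same form $Q_C$ on $\U_C$.

Let $c$ be a generic point of $\U_C\cap\U_{C''}$. The line $\kappa\mapsto c^\kappa$ passes from one of these alcoves to the other through generic points of walls. By Proposition \ref{Prop:cross}, $Q_C=Q_{C''}$ near $c$. So the forms $Q_C$ glue to a holomorphic form on $\param^\circ$. It is $\Lambda$-periodic by Step 2. This proves (2).

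{\it Step 4}. We now have a connection $d-2\pi\ii a\,d\Omega-\hbar Q$ on $\param^\circ/\Lambda$. Its monodromy $\mathsf M_\gamma$ in the frame $Y$ is an entire function of $(a,\hbar)$. For a closed gallery, \eqref{eq:key} says that continuation along $\gamma$ sends $Y\Gamma_-$ to $Y\Gamma_-[\Phi_\gamma]$. In other words,
$$\mathsf M_\gamma\Gamma_-=\Gamma_-[\Phi_\gamma]$$
as power series in $\hbar$, for $\operatorname{Re}a<0$. Both sides are meromorphic in $(a,\hbar)$, so the equality holds everywhere.

By \eqref{eq:framing}, this is statement (3) for the classes $[\Delta_{(\lambda,0)}]$. These classes form a basis of $K$ over $\Q(t,q)$, so (3) holds for all $F\in K$. Since the closed galleries generate $\Pi$, it holds for all $\gamma$. \qed

\subsection{Computing the monodromy}
Combining the theorem with \eqref{eq:P} and Corollary \ref{Cor:K}, we obtain the following.

\begin{Cor}\label{Cor:algorithm}
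Let $C_0,\ldots,C_r=C_0+\psi$ be a closed gallery with path $\gamma$. Put $B_0=1$ and $B_{j+1}=B_j(E_j^0)^{-1}$, where $E_j^0$ is the sum of the terms of $B_j^\dagger EB_j$ whose exponents vanish on the wall between $C_j$ and $C_{j+1}$. Then both the action of $\Phi_\gamma$ on the classes $[\Delta_{(\lambda,0)}]$ and the monodromy along $\gamma$ on their flat sections are given by
$$B_r\,t^{-\Omega(\psi)}q^{-\mathbf d}.$$
The diagonal matrix $\mathbf d$ is determined by the condition that this product fixes $\rho$ at $tq=1$.
\end{Cor}

For example, let $W=\{\pm1\}$ and $n=1$. Then $c_{\operatorname{triv}}=-c$ and $c_{\operatorname{sgn}}=c$. Take the gallery $(0,\frac12),(\frac12,1),(0,\frac12)$, whose path goes once around $c=\frac12$. In the basis $\operatorname{triv},\operatorname{sgn}$ we find
$$[\Phi_\gamma]=q\begin{pmatrix}1&(1-q)t\\0&1\end{pmatrix}\begin{pmatrix}1&0\\(q^{-1}-1)t^{-1}&1\end{pmatrix}.$$
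The eigenvalues are $1$ and $q^2$. This agrees with the known quantum product of $[\C^2/\pm1]$, see \cite{BG}, in which multiplication by the twisted class has trace $-\hbar\tan(u/2)$.

\section{Open problems}\label{S_open}
\subsection{General symplectic reflection groups}
The statement of Theorem \ref{Thm:main} has a natural analog for any finite subgroup of $\operatorname{Sp}(V)$, with $\T$ replaced by the dilation torus. Our proof does not cover this case. Both the exceptional collection and the variable $a$ come from an invariant Lagrangian decomposition of $V$.

\subsection{Irreducible modules}
We have determined the images of the Verma modules under the wall-crossing functors, but not the images of the irreducible modules. By analogy with Lusztig's conjectures for Lie algebras, one expects the irreducible graded $\bar H_c$-modules with $c/p$ in an alcove to give the Kazhdan--Lusztig type basis attached to the corresponding collection $X^\gamma$. Together with \eqref{eq:P}, this would compute their characters. It requires a positivity statement that we do not prove.

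\end{document}
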